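# Curve test for pseudoconvex hypersurfaces and peak functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bedford and Fornæss constructed a holomorphic peak function at every boundary point of finite type of a pseudoconvex domain in $\mathbb C^2$. Whether this is possible in higher dimension is a long-standing problem.

We settle the problem in all dimensions. In $\mathbb C^3$, every point of finite type is a peak point. In $\mathbb C^n$ with $n\ge4$, there are counterexamples with polynomial boundary. The positive result comes from a curve test, which shows that the orders of contact of all holomorphic curves are computed by a single ideal.

## 1 Introduction

### 1.1 Main result

Let $\Omega=\{r<0\}\subset\mathbb C^n$ be a bounded pseudoconvex domain with smooth boundary. A point $p\in\partial\Omega$ is a *peak point* if some $\varphi\in C(\overline\Omega)$, holomorphic in $\Omega$, satisfies $\varphi(p)=1$ and $|\varphi|<1$ elsewhere. It is of *finite type* if there is $M$ such that $\nu(r\circ\gamma)\le M\nu(\gamma-p)$ for every nonconstant germ of a holomorphic curve $\gamma$ at $p$. Here $\nu$ is the vanishing order.

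Points of finite type in $\mathbb C^2$ are peak points [BF]; see also [FSi, FM]. The same holds at semiregular, or h-extendible, points in any dimension [DH, Y1], and for certain further classes [N1]. There are smooth counterexamples of infinite type [Y2]. The general case of finite type is the main problem of the survey [N2]. To our knowledge it has remained open in every dimension $n\ge3$, even for real analytic boundaries.

**Theorem 1.1 (Theorem 6.1).** *If $n=3$, every boundary point of finite type has a Hölder continuous peak function.*

**Theorem 1.2 (Theorem 7.1).** *For every $n\ge4$ there is a bounded pseudoconvex domain of finite type in $\mathbb C^n$, defined by a plurisubharmonic polynomial, with a boundary point that is not a peak point. This domain is not complete for the Carathéodory distance.*

Consequently, every bounded pseudoconvex domain of finite type in $\mathbb C^3$ is Carathéodory complete. We also obtain the exact order of growth of its Bergman kernel along normals (Corollary 6.3). This includes the logarithmic growth found by Herbort [He]. For model domains governed by Newton polyhedra, see Kamimoto [Ka].

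**Remark 1.3.** Two recent preprints treat neighbouring questions for finite type: Kobayashi completeness [Ed], and the failure of bounded solvability of $\bar\partial$ [Du]. Neither is used here.

### 1.2 Orders of contact and complex blowings up

The strategy comes from Mochizuki's curve test for enhanced ind-sheaves [Mo]. There, real subanalytic data on a complex surface are shown to be complex analytic. One tests their leading terms on holomorphic curves, blows up the points where the generic description fails, and excludes infinite sequences of such points. No theorem of [Mo] is needed below.

We apply this strategy to the restriction $g$ of $r$ to a complex surface tangent to $\partial\Omega\subset\mathbb C^3$. Pseudoconvexity controls the leading terms, and finite type stops the blowings up. We obtain an ideal $\mathfrak b$ with
$$\nu(g\circ\gamma)=2\nu(\mathfrak b\circ\gamma)\quad\text{for all curves }\gamma .$$
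The finiteness of the exceptional directions at the first step is known from [N1, BS]. Newton polygons were used to find maximally tangent curves in [FSt].

The ideal degenerates the surface to a cone, on which $g$ becomes a homogeneous plurisubharmonic function. We bump this function in the ambient space of the cone. An entire function with the bumped weight and an integral transform then give the peak function, in the spirit of [BF].

### 1.3 An obstruction in higher dimension

The passage from a divisor to the ideal $\mathfrak b$ uses Zariski's theory of complete ideals, which is special to surfaces. The counterexample is designed around the failure of this step.

We start from a polynomial of Kohn–Nirenberg type [KN] in a holomorphic function $p$. We twist it near one zero of $p$, using interpolation by real polynomials. Holomorphic functions cannot follow the twist, and the residue theorem forces the bounded ones to be almost independent of $p$. The mechanism was suggested by Zariski's non-finitely generated section rings [Za] and by Ueda's obstruction classes [Ue].

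# Part I. Preliminaries

## 2 Pseudoconvexity and conformal martingales

This section fixes the notation and collects the tools used in Part II.

### 2.1 Some notation

We abbreviate plurisubharmonic to psh, and write $L_\phi$ for the Levi form of $\phi$. A *pure term* is a holomorphic or antiholomorphic monomial.

In §§2–6, $\Omega\subset\mathbb C^3$ and $p=0$ is of finite type, with an integer bound $M$. Absorbing the pure terms into one coordinate, we choose $(z,w)\in\mathbb C^2\times\mathbb C$ such that
$$r=2\operatorname{Re}w+g(z)+O\big(|w|(|z|+|w|)\big)+O(|z|^{M+1}).\tag{2.1}$$
Here $g$ is a real polynomial without pure terms. Then $\nu(g\circ\gamma)\le M\nu(\gamma)$ for every curve $\gamma$ through $0\in\mathbb C^2$.

A real homogeneous polynomial $q\neq0$ on $\mathbb C$ is *admissible* if it is subharmonic and has no pure terms. Such a $q$ is nowhere harmonic, so $\Delta q$ has positive mean on the unit circle. Hence its degree $d$ is even, and its coefficient of $|u|^d$ is positive.

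### 2.2 Limits of rescaled functions

**Lemma 2.1.** *Let $\phi_j$ be holomorphic maps from a complex manifold to $\mathbb C^2$, and let $\delta_j\to0^+$. Suppose that, locally uniformly, $|\phi_j|^{M+1}/\delta_j\to0$ and $g\circ\phi_j/\delta_j\to Q$. Then $Q$ is psh.*

**Proof.** Comparison with the nearest boundary point gives, near $0$,
$$L_r(X)\ge-C\big(|r||X|^2+|\partial r(X)||X|\big).$$
Fix $a,K>0$. Completing the square gives $L_{\exp(ar/\delta)}(X)\ge-C'|X|^2$ on $\{|r|\le K\delta\}$, with $C'$ independent of $\delta$. Thus, on relatively compact open sets, $e^{aQ}$ is the uniform limit of the psh functions $\exp(ar(\phi_j,0)/\delta_j)+C'|\phi_j|^2$. Finally, $(e^{aQ}-1)/a\to Q$ as $a\to0$. ∎

### 2.3 Conformal martingales

A *conformal martingale* is a bounded continuous process $Z$ in $\mathbb C^N$ such that all $Z_a$ and $Z_aZ_b$ are martingales. Write $d\langle Z_a,\bar Z_b\rangle=C_{ab}\,dA$, where $A$ is the total quadratic variation. We use the following standard facts [RY, Chapters V, VI, XIII].

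- **(M1)** For a polynomial $h$, the process $h(Z)$ is a time-changed planar Brownian motion. Hence $Z$ never returns to an algebraic set after leaving it.
- **(M2)** While $Z$ moves in a complex submanifold on which $\phi$ is smooth, the drift of $\phi(Z)$ is $\operatorname{tr}(CL_\phi)\,dA$. If $W$ is a real submanifold, the range of $C$ lies in $T^{1,0}W$ at almost every time with $Z\in W$. The latter follows from the occupation times formula.
- **(M3)** Consider a sequence of conformal martingales in a fixed compact set, each parametrized by $A$ and constant afterwards. Their moments satisfy Kolmogorov's criterion, and $\mathbb E A_\infty$ is bounded. So a subsequence converges in law, on $[0,\infty]$, to a conformal martingale.

We also use Poletsky's theorem [Po]. If $\phi$ is continuous on an open set $O$, its largest psh minorant at $y$ is the infimum of the boundary means of $\phi$ over closed analytic discs in $O$ centred at $y$. Such a disc, composed with stopped Brownian motion, is a conformal martingale.

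**Lemma 2.2.** *Let $P$ be real analytic and psh on a complex submanifold of $\mathbb C^N$, and not harmonic on any germ of a complex curve. If $Z$ is a conformal martingale in this submanifold and $P(Z)$ has no drift, then $Z$ is constant.*

**Proof.** Let $W$ be a real analytic submanifold. Let $W'\subset W$ be the analytic subset on which $T^{1,0}W\cap\ker L_P\neq0$. The theorem of Diederich and Fornæss [DF] (see also [K2]), applied to the hypersurface $2\operatorname{Re}w+P=0$, says that if $W'$ has interior in $W$, then $P$ is harmonic on some curve. So $\dim W'<\dim W$.

By induction on the dimension, countably many sets $W\setminus W'$ cover the manifold. On each of them (M2) gives $C=0$ at almost every time. ∎

# Part II. Defining functions and complex blowings up

## 3 Sequences of complex blowings up

We resolve the function $g$ by blowing up points.

### 3.1 Statements

Let $\pi:X\to\mathbb C^2$ be a composition of blowings up at points over $0$. For an exceptional curve $E=\{u=0\}$, with local coordinates $(x,u)$, write
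$$g\circ\pi=Q_E(x,u)+O(|u|^{d_E+1}),\qquad Q_E=\sum_{a+b=d_E}c_{ab}(x)u^a\bar u^b\not\equiv0 .$$
We regard $Q_E$ as a function on the normal bundle $N_E$. Set $D=\sum d_EE$, and let $\mu_E$ be the order of the maximal ideal along $E$. A general curve transversal to $E$ shows that
$$d_E\le M\mu_E.\tag{3.1}$$

**Theorem 3.1.** *We can choose $\pi$ so that the following holds.*

- *Each $d_E$ is even, each $Q_E$ is psh, and $D\cdot E\le0$.*
- *Near each $x_0\in\pi^{-1}(0)$ there are a holomorphic function $s$ and an admissible polynomial $q$, of some degree $d$, such that $s^d$ is an equation of $D$ and*
$$g\circ\pi=q(s)+o(|s|^d)\qquad(x\to x_0).\tag{3.2}$$

**Corollary 3.2.** *There is an ideal $\mathfrak b=(f_1,\dots,f_l)\subset\mathbb C[z]$, with zero set $\{0\}$, such that $\mathfrak b\mathcal O_X=\mathcal O_X(-D/2)$. It satisfies $\nu(g\circ\gamma)=2\nu(\mathfrak b\circ\gamma)$ for every curve $\gamma$ through $0$. Near $0$ we have $|g|\lesssim|f|^2$ and $|z|^M\lesssim|f|^2$.*

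**Proof.** A line bundle on $X$ of nonnegative degree on all exceptional curves is generated by global sections. This is Zariski's theorem [Li, Theorem 12.1]. Take $\mathfrak b=\pi_*\mathcal O_X(-D/2)$, and use (3.1) and (3.2). ∎

### 3.2 Leading terms

Let $X$ be arbitrary. By (3.1), Lemma 2.1 applies to the maps $(x,u)\mapsto\pi(x,tu)$ with $\delta=t^{d_E}$. So $Q_E$ is psh.

For fixed $x$, the map $u\mapsto\pi(x,u)$ sends $0$ to $0$. Therefore $Q_E(x,\cdot)$ has no pure terms, and it is admissible or zero. In particular $d_E$ is even. The circular mean of $Q_E$ is a psh function $c(x)|u|^{d_E}$ with $c\not\equiv0$. Substituting $u=e^{h(x)}$, with $h$ holomorphic, shows that $\log c$ is subharmonic.

Define the *excess* of a point $x\in\pi^{-1}(0)$ by
$$e(x)=\operatorname{ord}_x(g\circ\pi)-\sum_{E\ni x}d_E\ \ge0 .$$
For the origin of $\mathbb C^2$, set $e=\operatorname{ord}_0g$. Blowing up $x$ replaces $D$ by its pull back plus $e(x)E_x$, where $E_x$ is the new curve.

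**Lemma 3.3.** *We have $\sum_{x\in E}e(x)\le-D\cdot E$.*

**Proof.** The function $c^{1/d_E}|u|$ is a singular norm on $N_E$. By the Poincaré–Lelong formula, the Riesz measure of $\log c$ has mass $-d_EE^2$, where $\log|x|$ has mass $1$. Its atom at $x$ is at least $\operatorname{ord}_xc$. Since $c|u|^{d_E}$ is part of the Taylor series of $g\circ\pi$,
$$\operatorname{ord}_xc\ \ge\ e(x)+\sum_{E'\ni x,\ E'\ne E}d_{E'} .$$
Sum over $x\in E$. ∎

### 3.3 Proof of Theorem 3.1

Immediately after blowing up $x$ we have $-D\cdot E_x=e(x)$. Each later blowing up of a point $x'$ on the strict transform of $E_x$ lowers this number by $e(x')$. Lemma 3.3 therefore gives
$$e(x)\ge\sum e(x')\tag{3.3}$$
for every finite set of infinitely near points $x'$ lying on $E_x$ or on its strict transforms. So the infinitely near points with $e>0$ form a finitely branching tree.

Suppose this tree contains an infinite chain $x_0,x_1,\dots$. The positive integers $e(x_j)$ are nonincreasing, hence eventually constant. By (3.3), each $E_{x_i}$ contains only finitely many later points, and for large $i$ it contains only $x_{i+1}$. Thus, for large $j$, the point $x_j$ lies on only one exceptional curve. Then $\mu_{E_{x_j}}$ is eventually constant, while $d_{E_{x_j}}$ increases strictly. This contradicts (3.1).

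The tree is therefore finite. Blow up all its points. Then $e=0$ everywhere on $\pi^{-1}(0)$, and $D\cdot E\le0$ by Lemma 3.3.

At a smooth point $x_0$ of $\pi^{-1}(0)$, take $s=u$ and $q=Q_E(x_0,\cdot)$. This is nonzero because $e(x_0)=0$.

At a cross point, let $E_i=\{u_i=0\}$ and $d_i=d_{E_i}$. Then
$$g\circ\pi=R+O\big(|u_1|^{d_1}|u_2|^{d_2}|u|\big),\qquad R=\sum_{a+b=(d_1,d_2)}c_{ab}u^a\bar u^b\ne0 .$$
The polynomial $R$ is a limit of rescalings of $Q_{E_1}$, so it is psh. Set $d=\gcd(d_1,d_2)$ and $s=u_1^{d_1/d}u_2^{d_2/d}$. On each nonzero level set of $s$, which is a copy of $\mathbb C^*$, the function $R$ is bounded and subharmonic, hence constant. Comparing monomials gives $R=q(s)$ for a homogeneous polynomial $q$. It is subharmonic and, like $Q_{E_1}$, has no pure terms. ∎

## 4 The limit cone

We use $\mathfrak b$ to degenerate $(\mathbb C^2,g)$ to a homogeneous model.

### 4.1 Statement

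Let $k$ be a common multiple of the $d_E$. Given positive integers $m_1,\dots,m_N$, set $\lambda\cdot y=(\lambda^{m_j}y_j)$ on $\mathbb C^N$. Define $\|y\|$ by $|\,\|y\|^{-1}\cdot y\,|=1$, and put $\rho=\|y\|^k$. A function $\phi$ is *homogeneous* if $\phi(\lambda\cdot y)=\lambda^k\phi(y)$ for $\lambda>0$.

**Proposition 4.1.** *There exist weights $m_j$, a polynomial map $h:\mathbb C^2\to\mathbb C^N$, a $\mathbb C^*$-stable algebraic set $Y\subset\mathbb C^N$, and a continuous homogeneous function $P$ on $Y$ with the following properties.*

1. *$\rho(h(z))\asymp|f(z)|^2$ near $0$.*
2. *If $z_j\to0$, $t_j\to0^+$ and $t_j^{-1}\cdot h(z_j)\to y$, then $y\in Y$ and $g(z_j)/t_j^k\to P(y)$.*
3. *There is a union $Y^1$ of $0$ and finitely many orbits such that $Y\setminus Y^1$ is smooth. The function $P$ is real analytic and psh on $Y\setminus Y^1$ and on each orbit.*
4. *$P$ is not harmonic on any germ of a curve in $Y\setminus Y^1$ or in an orbit.*

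### 4.2 Construction

Consider the graph of $f(z)/t^{k/2}$ over $\{t\ne0\}$. Let $\mathcal Y$ and $\mathcal X$ be the normalizations of its closures in $\mathbb C^2\times\mathbb C\times\mathbb C^l$ and in $X\times\mathbb C\times\mathbb C^l$. The map $\mathcal X\to\mathcal Y$ is proper and birational. By Zariski's main theorem its fibres are connected.

The group $\mathbb C^*$ acts on both spaces by $t\mapsto\lambda^{-1}t$. The coordinate ring of $\mathcal Y$ is a graded subring of $\mathbb C[z,t^{\pm1}]$. It is generated by $z$, $t$ and finitely many functions $y_j=h_j(z)/t^{m_j}$ with $m_j\ge1$. We include the $f_i/t^{k/2}$ among them.

On $\{t=0\}$ we have $z=0$, so this fibre is an algebraic set $Y\subset\mathbb C^N$. Since normalization is finite, taking $t=|f(z)|^{2/k}$ proves (1).

Over a neighbourhood of $x_0\in\pi^{-1}(0)$, the space $\mathcal X$ is the normalization of $\{s=t^{k/d}\eta\}$. By (3.2), the function $g/t^k$ on $\{t>0\}$ tends to $q(\eta)$ at each point of $\mathcal X_0=\{t=0\}$ above $x_0$. This defines a continuous function on $\mathcal X_0$. Away from the cross points, $\mathcal X_0$ is an open subset of $\coprod N_E$, and the function is $Q_E(x,\eta)$.

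A compact curve in $\mathcal X_0$ maps finitely to $X$. On it our function is continuous, and subharmonic outside a finite set, so it is constant. It is therefore constant on the fibres of $\mathcal X_0\to Y$, and descends to a continuous function $P$ on $Y$. Properness gives (2).

For $y\ne0$ we have
$$P(\lambda\cdot y)=q(\lambda^{k/d}\eta)\qquad(\lambda\in\mathbb C^*),\tag{4.1}$$
with $q$ admissible and $\eta\neq0$. Indeed, the points with $\eta=0$ are fixed by $\mathbb C^*$, and so map to $0$. This proves homogeneity and the claims about orbits.

The map $\mathcal X\to\mathcal Y$ is an isomorphism outside a $\mathbb C^*$-stable subset of codimension two in $\mathcal Y$. Thus, outside finitely many orbits, $Y$ is an open subset of $\coprod N_E$ and $P=Q_E$. This proves (3).

### 4.3 Absence of harmonic curves

Suppose that $Q_E$ is harmonic on a curve germ $C\subset Y\setminus Y^1$. In a standard chart of $N_E$, its polarization $Q(\zeta,\bar\zeta')$ is a polynomial. It vanishes when either fibre coordinate is zero.

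For $\zeta_1,\zeta_2\in C$, harmonicity shows that $Q(\cdot,\bar\zeta_1)-Q(\cdot,\bar\zeta_2)$ is constant on $C$. If one of these polynomials is nonzero, then it is nonconstant, so $C$ is algebraic. Otherwise, each polynomial $\zeta'\mapsto\overline{Q(\zeta,\bar\zeta')}$ is constant on $C$, and one of them is nonconstant. Again $C$ is algebraic.

So $C$ lies in a closed irreducible curve $C'\subset Y$. By analytic continuation, $P$ is harmonic on $C'$ outside a finite set. Parametrize a branch of $C'$ at infinity by $y(\sigma)$, $\sigma\to\infty$. After replacing $\sigma$ by a power, there is an integer $a>0$ with $\sigma^{-a}\cdot y(\sigma)\to y_\infty\in Y\setminus\{0\}$. Then
$$R^{-ak}P(y(R\sigma))\longrightarrow P(\sigma^a\cdot y_\infty)\qquad(R\to\infty)$$
locally uniformly on $\mathbb C^*$. The limit is harmonic, which contradicts (4.1). This proves (4), and Proposition 4.1. ∎

## 5 Bumping on the cone

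We replace $P$ by a strictly smaller psh function defined on all of $\mathbb C^N$.

### 5.1 Statement

**Proposition 5.1.** *There are $c>0$ and a continuous homogeneous psh function $\Phi$ on $\mathbb C^N$ such that $\Phi\le P-c\rho$ on $Y$.*

### 5.2 Local approximation

**Lemma 5.2.** *Let $S\subset Y$ be compact, and let $B,\epsilon>0$. There are $A>0$ and a smooth psh function $u$ near $S$ in $\mathbb C^N$ such that $|u-(AP-B|y|^2)|<\epsilon$ on $S$.*

**Proof.** Let $Z$ be a conformal martingale in $Y$. By (M1), it passes through $\{0\}$, $Y^1\setminus\{0\}$ and $Y\setminus Y^1$ in this order, possibly omitting some of them. By Proposition 4.1(3), $P(Z)$ is a submartingale. If $\mathbb EP(Z_\infty)=\mathbb EP(Z_0)$, then $P(Z)$ has no drift, and $Z$ is constant by Lemma 2.2 and Proposition 4.1(4).

Extend $P$ continuously to $\mathbb C^N$. Consider the largest psh minorant of $AP-B|y|^2$ on a neighbourhood $O$ of $S$. If, for some $A$ and $O$, it is at least $AP-B|y|^2-\epsilon/2$ on $S$, then a mollification of it has the required property.

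Suppose this never happens. Fix $A$, and let $O$ shrink to $S$. Poletsky's theorem and (M3) give a conformal martingale in $S$ with
$$0\le A\,\mathbb E\big(P(Z_\infty)-P(Z_0)\big)\le B\,\mathbb E|Z_\infty-Z_0|^2-\epsilon/2 .$$
Let $A\to\infty$ and apply (M3) again. We obtain a nonconstant conformal martingale with $\mathbb EP(Z_\infty)=\mathbb EP(Z_0)$, which is impossible. ∎

### 5.3 Proof of Proposition 5.1

We first glue dilates of one local function, by Richberg's method. On the shell $\{1/4\le\|y\|\le4\}$ choose a smooth function $\chi\le-\rho$. We require $\chi=-\rho$ for $1/2\le\|y\|\le2$, and $\chi\le-3\rho$ near the boundary. Choose $B$ so that $\chi+B|y|^2$ is psh.

Apply Lemma 5.2 to the intersection $S$ of the shell with $Y$. The function $v=u+B|y|^2+\chi$ is psh near $S$, and we may assume $|v-AP-\chi|<\rho/2$ on $S$. Put $v_j(y)=2^{jk}v(2^{-j}\cdot y)$ for $j\in\mathbb Z$.

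At each point of $Y\setminus\{0\}$, some $v_j$ exceeds $AP-3\rho/2$. Near the boundary of its own shell, $v_j$ is less than $AP-5\rho/2$ on $Y$. So a regularized maximum of the $v_j$ defines a smooth psh function $\Phi_1$ near $Y\setminus\{0\}$. It satisfies $\Phi_1(2\cdot y)=2^k\Phi_1(y)$, and $\Phi_1\le AP-\rho/4$ on $Y\setminus\{0\}$.

Next we extend $\Phi_1$. The level sets of $\|y\|$ are ellipsoids. Hence $\log\|y\|$ is psh, and the kernel of its Levi form is the direction of the orbit. Choose equations $G_i$ of $Y$ with a common weighted degree $a$, and set
$$\Theta=\Big(\sum|G_i|^2\Big)^{k/(4a)}\|y\|^{k/2}.$$
This function is homogeneous and psh, and vanishes on $Y$. Off $Y$ it is smooth and strictly psh, because $\log\Theta$ has nonzero derivative along orbits.

Let $\theta$ be a cutoff function, invariant under $y\mapsto2\cdot y$, supported in the domain of $\Phi_1$ and equal to $1$ near $Y\setminus\{0\}$. By compactness modulo dilation, $\Phi_2=(\theta\Phi_1+A'\Theta)/A$ is psh on $\mathbb C^N\setminus\{0\}$ for large $A'$. It extends continuously, and hence as a psh function, across $0$. Take
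$$\Phi(y)=\max_{1\le\lambda\le2}\lambda^{-k}\Phi_2(\lambda\cdot y).\qquad∎$$

**Corollary 5.3.** *There are an entire function $F$ on $\mathbb C^N$ with $F(0)=1$, and constants $c_1,C>0$, such that for $z$ near $0$,*
$$|F(\sigma^{1/k}\cdot h(z))|\le
\begin{cases}
C\exp\big(\sigma(g(z)/2-c_1|f(z)|^2)\big)&(\sigma>0),\\
C\exp\big(C|\sigma||f(z)|^2\big)&(\operatorname{Re}\sigma>0).
\end{cases}$$

**Proof.** By Hörmander's theorem [Hö, Theorem 4.4.4], there is an entire $F$ with $F(0)=1$ and $\int|F|^2e^{-\Phi}(1+|y|^2)^{-3N}<\infty$. The oscillation of $\Phi$ on the unit ball around $y$ is $o(\rho(y))$ as $y\to\infty$. So the mean value inequality gives $|F|^2\lesssim e^{\Phi+c\rho/4}$.

Apply Proposition 4.1(2) with $t=\|h(z)\|$. It gives $\Phi(h(z))\le g(z)-\frac34c\rho(h(z))$ for small $z$. Both estimates now follow from homogeneity and Proposition 4.1(1). ∎

# Part III. Peak functions

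## 6 Three dimensional case

### 6.1 Statement

Set $\Xi=|w|+|f(z)|^2$. By Corollary 3.2, $r=2\operatorname{Re}w+g+o(\Xi)$ near $0$.

**Theorem 6.1.** *There are $\alpha>0$ and a peak function $\varphi$ at $0$ that is Hölder continuous of order $\alpha$ on $\overline\Omega$ and satisfies $|1-\varphi|\asymp\Xi^\alpha$ near $0$.*

### 6.2 Proof of Theorem 6.1

For $|\arg\sigma|\le\pi/4$, put
$$\Psi(\sigma)=e^{\sigma w}F(\sigma^{1/k}\cdot h(z)).$$
Let $V=\{r<c_2\Xi\}\cap U$, where $c_2>0$ and the neighbourhood $U$ of $0$ are small. It contains $(\overline\Omega\cap U)\setminus\{0\}$.

**Lemma 6.2.** *There is $c_3>0$ such that, for each point of $V$, we have $|\Psi(\sigma)|\le Ce^{-c_3|\sigma|\Xi}$ on one of the rays $\arg\sigma=0,\pm\pi/4$.*

**Proof.** On $V$ we have $\operatorname{Re}w+g/2\le c_2\Xi$. Fix a large $K$. If $|w|\le K|f|^2$, use the first estimate of Corollary 5.3 on the positive axis, with $c_2<c_1/(2K+2)$.

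If $|w|>K|f|^2$, then $\operatorname{Re}w\le|w|/10$. So $\operatorname{Re}(e^{i\theta}w)\le-|w|/2$ for one of $\theta=\pm\pi/4$, and the second estimate applies. ∎

For $0<\alpha\le1/(2k)$, define
$$u(z,w)=\int_0^{\infty e^{i\theta}}(1-\Psi(\sigma))\,\sigma^{-1-\alpha}\,d\sigma,\tag{6.1}$$
along any of the three rays on which $\Psi$ decays exponentially. For $|\sigma|\Xi\le1$ we have $|1-\Psi|\lesssim(|\sigma|\Xi)^{1/k}$, so the integral converges.

If two rays qualify, then $\Psi$ is bounded between them by the Phragmén–Lindelöf principle, and the two integrals agree. The same ray can be used at all nearby points. Thus $u$ is holomorphic on $V$.

Split (6.1) at $|\sigma|=1/\Xi$. The term $1$ on the outer part contributes $e^{-i\alpha\theta}\Xi^\alpha/\alpha$. The other terms are $O(\Xi^\alpha)$, uniformly in $\alpha$. Hence
$$u=\Xi^\alpha\big(\alpha^{-1}+O(1)\big).$$
Fix $\alpha$ so small that $\operatorname{Re}u\asymp|u|\asymp\Xi^\alpha$.

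The functions $r$ and $\Xi$ are Lipschitz. So $V$ contains a ball of radius comparable to $\Xi$ around each point of $\overline\Omega\setminus\{0\}$ near $0$. Cauchy's estimates then show that $u$, extended by $u(0)=0$, is Hölder continuous of order $\alpha$ on $\overline\Omega$ near $0$.

The passage to a global function is the usual one [HS]. Let $\chi\ge0$ be a cutoff function with small support, equal to $1$ near $0$. By Kohn's theorem [K1], there is $v\in C^1(\overline\Omega)$ with $\bar\partial v=u^{-1}\bar\partial\chi$. For large $A$, the holomorphic function $H=\chi/u-v+A$ satisfies $\operatorname{Re}H\ge1$ on $\overline\Omega\setminus\{0\}$. Then $\varphi=(H-1)/(H+1)$ has the required properties. ∎

### 6.3 The Bergman kernel

Let $A_E$ be one plus the order of the Jacobian of $\pi$ along $E$. Let $\kappa=\min_E2A_E/d_E$, the log canonical threshold of $\mathfrak b$. Put $\ell=1$ if two curves attaining the minimum meet, and $\ell=0$ otherwise.

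**Corollary 6.3.** *As $\delta\to0^+$, the Bergman kernel on the diagonal satisfies*
$$K_\Omega(0,-\delta)\asymp\delta^{-2-\kappa}\,|\log\delta|^{-\ell}.$$

**Proof.** Cover $\pi^{-1}(0)$ by finitely many polydiscs centred on it, in which $|f\circ\pi|$ and the Jacobian are comparable to monomials. Integration gives $\operatorname{vol}\{\Xi<\delta\}\asymp\delta^{2+\kappa}|\log\delta|^\ell$.

For the lower bound, use the function $(1+\delta^{-\alpha}H^{-1})^{-j}$ with $j$ large. It is bounded below at $(0,-\delta)$, and it is $O\big((1+\Xi/\delta)^{-j\alpha}\big)$. So its squared norm is $O(\operatorname{vol}\{\Xi<\delta\})$.

For the upper bound, $\Omega$ contains $\{|w+\delta|<\delta/2,\ |f|^2<c'\delta\}$ for small $c'$. Apply the mean value inequality in $w$, and then on the Reinhardt subdomains of the polydiscs, with the monomial weights. ∎

## 7 Higher dimensional case

This section is independent of §§2–6.

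### 7.1 Statement

Let $m=121^2$.

**Theorem 7.1.** *There is a real psh polynomial $P$ on $\mathbb C^3$, homogeneous of degree $4m$, such that the domain*
$$\Omega=\{(z,w)\in\mathbb C^3\times\mathbb C\ :\ |w|^2+P(z)+|z|^{10m}<1\}$$
*has the following property. There is a constant $C$ such that every bounded holomorphic function $F$ on $\Omega$ satisfies*
$$|F(0,w)-F(0,w')|\le C\|F\|_\infty|w-w'|^{1/241}\qquad(|w|,|w'|<1).\tag{7.1}$$

Let us deduce Theorem 1.2. The domain $\Omega$ is bounded and pseudoconvex. Its boundary is smooth, because $P+|z|^{10m}$ has positive radial derivative where it equals $1$. Being compact and real analytic, the boundary is of finite type [DF].

The powers of a peak function at $(0,1)$ would violate (7.1). Moreover, (7.1) shows that $(0,1-1/j)$ is a Cauchy sequence for the Carathéodory distance. For $n>4$, add $|z'|^2$, with $z'\in\mathbb C^{n-4}$, to the defining function, and restrict to $z'=0$.

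### 7.2 The untwisted polynomial

Write $z=(x_0,x_1,y)$. On $\{x_0\ne0\}$ we also use the coordinates
$$t=x_0,\qquad\xi=x_1/x_0,\qquad v=y/x_0 .$$
Let $\Lambda=\{a+ib:1\le a,b\le121,\ a,b\in\mathbb Z\}$, and set
$$p=\prod_{\omega\in\Lambda}(x_1-\omega x_0)=p_1p_2,\qquad\deg p_1=6 .$$
We write $p(\xi)$ for $p(1,\xi)$, and similarly for $p_1,p_2$. Fix a root $\omega_*$ of $p_2$.

The polynomial $q(\eta)=|\eta|^4+\frac54|\eta|^2\operatorname{Re}\eta^2$ is subharmonic, and $q(i\tau)=-\tau^4/4$ for real $\tau$. Set
$$P_0=q(p)+|y^5p_1p_2^2|^2\,|z|^2+|y|^{60}|z|^{4m-60}.$$
It is psh, and has terms of bidegrees $(2m,2m)$, $(3m,m)$ and $(m,3m)$.

Let $d=|p|+|y|$. On the unit sphere, $d$ is comparable to the distance from the $m$ lines $\{p=y=0\}$.

**Lemma 7.2.** *On the unit sphere, $L_{P_0}(X)\gtrsim|y|^{12}d^{60}|X|^2$.*

**Proof.** Let $b$ be a homogeneous holomorphic polynomial, and write $X=\lambda z+X'$ with $X'\perp z$. Then
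$$L_{|b|^2|z|^2}(X)=|b|^2|X'|^2+\big|(\deg b+1)b\lambda+db(X')\big|^2\gtrsim\frac{|b|^4}{(|b|+|db|)^2}|X|^2 .$$
For $b=y^5p_1p_2^2$, this is $\gtrsim|y|^{12}|p|^6|X|^2$. For $b=y^{30}z_i^{2m-31}$, with $z_i$ a largest coordinate, it is $\gtrsim|y|^{62}|X|^2$. Each of these two functions $|b|^2|z|^2$ is a summand of $P_0$ with a psh remainder. Average the two bounds. ∎

### 7.3 The twist

For $0<\epsilon\le1$, consider the automorphism
$$\vartheta(t,\xi,v)=(t,\ \xi-\epsilon v^{14},\ v)$$
of $\{x_0\neq0\}$. For $\omega\in\Lambda$, let $\mathfrak m_\omega=(\xi-\omega,\bar\xi-\bar\omega,v,\bar v)$.

**Lemma 7.3.** *There is a real polynomial $P$, with the same bidegrees as $P_0$, such that the following holds. All coefficients in these ideal memberships are $O(\epsilon)$.*

- *$P-P_0\in(y,\bar y)^{14}$.*
- *$P-P_0\in(v,\bar v)^{14}\mathfrak m_\omega^{60}$ near the line $\{\xi=\omega,\ v=0\}$, for each $\omega\ne\omega_*$.*
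- *$P-P_0\circ\vartheta\in(v,\bar v)^{14}\mathfrak m_{\omega_*}^{60}$ near the line $\{\xi=\omega_*,\ v=0\}$.*

**Proof.** Expand
$$P_0\circ\vartheta-P_0=\sum t^{am}\bar t^{\,bm}v^j\bar v^{j'}D_{abjj'}(\xi,\bar\xi).$$
Here $a,b\ge1$, $j+j'\ge14$, and the coefficients are $O(\epsilon)$.

For $j+j'<74$, choose a polynomial $T_{abjj'}(\xi,\bar\xi)$ that agrees with $D_{abjj'}$ to order $60$ at $\omega_*$ and vanishes to order $60$ at the other points of $\Lambda$. Since $\Lambda$ is a grid, we can do this by Hermite interpolation in $\operatorname{Re}\xi$ and $\operatorname{Im}\xi$ separately. The resulting $T$ depends linearly on $D$, and has total degree less than $2\cdot60\cdot121=14520$.

Since $14520+74\le m$, each expression $t^{am}\bar t^{\,bm}v^j\bar v^{j'}T_{abjj'}$ is a polynomial in $z,\bar z$. Add the real part of their sum to $P_0$. ∎

**Lemma 7.4.** *If $\epsilon$ is small, $P$ is psh.*

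**Proof.** By homogeneity, it suffices to work on the unit sphere. Fix a small neighbourhood of the line $\{\xi=\omega_*,\ v=0\}$. Outside it, the second derivatives of $P-P_0$ are $O(\epsilon|y|^{12}d^{60})$, and Lemma 7.2 applies.

Inside it, the same bound holds for $P-P_0\circ\vartheta$. The map $\vartheta$ is uniformly bi-Lipschitz there, and it preserves $|y|$ and $d$ up to constants. So $P_0\circ\vartheta$ also satisfies the estimate of Lemma 7.2. ∎

We fix such an $\epsilon>0$. From now on, constants may depend on it.

### 7.4 Subsets on which $P$ is negative

Choose $c_0>0$ such that $q\le-\tau^4/8$ on the disc $B_\tau=\{|\eta-i\tau|<c_0\tau\}$ for all $\tau>0$. Let $\tau$ be small, and put $\varrho=\tau^{1/4}$. Consider the points $z$ with $p(z)\in B_\tau$ that satisfy one of the following conditions. Here $c>0$ is small and $R$ is large.

- **(a)** $y=0$, and $\operatorname{dist}(\xi,\Lambda)\ge\varrho^2$ or $x_0=0$.
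- **(b)** $|\xi|\ge R$ and $|v|\le c|\xi|$.
- **(c)** $\varrho/2<|\xi-\omega|<2\varrho$ and $|v|\le c\varrho^{1/5}$, for a root $\omega$ of $p_1$.
- **(d)** $\varrho/2<|\xi-\omega|<2\varrho$ and $|v|\le c\varrho^{1/15}$, for a root $\omega\ne\omega_*$ of $p_2$.

Consider also:

- **(e)** the points $z$ such that $p(\vartheta(z))\in B_\tau$ and $\vartheta(z)$ satisfies the inequalities in (d) with $\omega=\omega_*$.

**Lemma 7.5.** *At all these points, $P+|z|^{10m}\le-\tau^4/16$.*

**Proof.** In every case $|z|^m\lesssim\tau/\varrho^2=\tau^{1/2}$, so $|z|^{10m}\lesssim\tau^5$.

In case (a), $P=q(p)$. In case (b), $|z|^m\asymp\tau$, and $P-q(p)=O(c\tau^4)$.

In the remaining cases $|t|^{4m}\asymp\tau^4\varrho^{-4}$. In cases (c) and (d), after division by $|t|^{4m}$, the terms of $P-q(p)$ are bounded by constant multiples of
$$|v|^{10}|p_1(\xi)|^2|p_2(\xi)|^4,\qquad|v|^{60},\qquad|v|^{14}(\varrho+|v|)^{60}.$$
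Each of these is $O(c\varrho^4)$. In case (e), the same computation applies to $P-q(p\circ\vartheta)$, by the third property in Lemma 7.3. ∎

### 7.5 A residue computation

Let $F$ be holomorphic on $\Omega$, with $|F|\le1$. The polynomial $P$ is invariant under multiplication of $z$ by $m$-th roots of unity. After averaging, which does not change $F(0,w)$, we may assume that $F$ is invariant too.

Fix $|w|<1$. We write $F(z,w)=G(\eta,\xi,v)$, where $\eta=p(z)$; this is well defined by the invariance. By Lemma 7.5, $G$ is holomorphic near the sets (a)–(e), and bounded by $1$ there. Expand
$$G=\sum_{j\ge0}G_j(\eta,\xi)v^j .$$

**Lemma 7.6.** *Uniformly in $F$ and $w$, we have $\tau\,|\partial_\eta G_0(i\tau,\infty)|\lesssim\tau^{1/60}$.*

**Proof.** By (a), $G_0(\eta,\cdot)$ is bounded and holomorphic outside the discs of radius $\varrho^2$ around $\Lambda$, including at $\infty$. Cauchy's formula gives $G_0(\eta,\xi)-G_0(\eta,\infty)=O(\varrho)$ when $\operatorname{dist}(\xi,\Lambda)\ge\varrho/2$. So, when $\operatorname{dist}(\xi,\Lambda)=\varrho$ and $\eta=i\tau$,
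$$\eta\,\partial_\eta G_0(\eta,\xi)=\eta\,\partial_\eta G_0(\eta,\infty)+O(\varrho),\qquad\partial_\xi G_0=O(1).\tag{7.2}$$

Set $\eta=i\tau$ and
$$I_\omega=\oint_{|\xi-\omega|=\varrho}G_{14}(\eta,\xi)\,p_1(\xi)^2\,d\xi .$$
By (b), $G_{14}=O(|\xi|^{-14})$ at infinity. The integrand is therefore $O(|\xi|^{-2})$, and
$$\sum_{\omega\in\Lambda}I_\omega=0.\tag{7.3}$$

At a root of $p_1$, Cauchy's estimate and (c) give $I_\omega=O(\varrho^{3-14/5})=O(\varrho^{1/5})$. At a root $\omega\ne\omega_*$ of $p_2$, (d) gives $I_\omega=O(\varrho^{1-14/15})=O(\varrho^{1/15})$.

Near $\omega_*$, let $\widetilde G$ be the expression of $F(\vartheta^{-1}(z),w)$ in the coordinates $(\eta,\xi,v)$. By (e), $\widetilde G_{14}=O(\varrho^{-14/15})$ on the circle, and clearly $\widetilde G_0=G_0$. For small $v$,
$$G(\eta,\xi,v)=\widetilde G\Big(\eta\,\frac{p(\xi-\epsilon v^{14})}{p(\xi)},\ \xi-\epsilon v^{14},\ v\Big).$$
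Comparing the coefficients of $v^{14}$, we obtain
$$G_{14}=\widetilde G_{14}-\epsilon\Big(\frac{p'(\xi)}{p(\xi)}\,\eta\,\partial_\eta G_0+\partial_\xi G_0\Big).$$
Together with (7.2), this gives
$$I_{\omega_*}=-2\pi i\,\epsilon\,p_1(\omega_*)^2\,\eta\,\partial_\eta G_0(\eta,\infty)+O(\varrho^{1/15}).$$
Since $p_1(\omega_*)\neq0$ and $\varrho^{1/15}=\tau^{1/60}$, the lemma follows from (7.3). ∎

### 7.6 Proof of Theorem 7.1

Set
$$F_\tau(w)=F\big((0,(i\tau)^{1/m},0),\,w\big).$$
For $|w|<1$, this equals $G_0(i\tau,\infty)$, and it tends to $F(0,w)$ as $\tau\to0$. Integrating Lemma 7.6 gives
$$|F_\tau(w)-F(0,w)|\lesssim\tau^{1/60}.$$

By Lemma 7.5(a), $F_\tau$ is holomorphic and bounded by $1$ on the larger disc $|w|^2<1+\tau^4/16$. So $|F_\tau'|\lesssim\tau^{-4}$ on the unit disc. Therefore
$$|F(0,w)-F(0,w')|\lesssim\tau^{1/60}+\tau^{-4}|w-w'|$$
for all small $\tau$. For $w$ close to $w'$, take $\tau=|w-w'|^{60/241}$. For the other pairs, (7.1) is trivial. ∎
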